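\documentclass[10pt]{article}
\title{Isolated curves on Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tT}{\widetilde{T}}

\begin{document}
\maketitle

\begin{abstract}
We show that every smooth complex projective Calabi--Yau threefold contains smooth connected curves of arbitrarily large genus which are \emph{isolated}, that is, whose normal bundle has no nonzero section. These curves are dense in the classical topology. The threefold need not be general, and it may be rigid.

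The curves are smoothings of large unions of complete intersections which almost satisfy more incidence conditions than they have parameters.
\end{abstract}

\section{Introduction}
The normal bundle of a smooth curve on a Calabi--Yau threefold has Euler characteristic zero. So one expects such a threefold to contain many curves which do not move. However, the curves that are easy to write down, such as complete intersections of ample divisors, come in large families. Throughout, a \emph{Calabi--Yau threefold} is a smooth connected complex projective threefold $X$ with $K_X\cong\OO_X$ and $H^1(X,\OO_X)=0$.

\begin{definition}
A smooth connected curve $C\subset X$ is \emph{isolated} if $H^0(C,N_C)=0$, where $N_C$ is the normal bundle.
\end{definition}

Clemens \cite{Cl} and Katz \cite{Ka} found isolated rational curves on a general quintic threefold by deforming a nodal quintic which contains a K3 surface. Building on work of Clemens and Kley \cite{CK}, Knutsen extended this method to curves of genus at most $22$ on general complete intersection Calabi--Yau threefolds \cite{Kn}. Yu added examples up to genus $29$ \cite{Yu1}. Zahariuc proved that a general quintic receives rigid stable maps from smooth curves of every genus, without showing that they are embeddings or infinitesimally rigid \cite{Za}.

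All of these results start from a special degeneration and concern the general member of a particular family. In the introduction of \cite{Yu2}, Yu records the expectation that Calabi--Yau threefolds contain isolated curves, and the conjecture that on complete intersections their genera are unbounded. Our main result confirms both.

\begin{theorem}\label{thm: main}
Every Calabi--Yau threefold $X$ contains isolated curves of arbitrarily large genus. They can be chosen to meet each of finitely many given nonempty subsets of $X$ which are open in the classical topology.
\end{theorem}

An isolated curve also has $H^1(N_C)=0$, so the relative Hilbert scheme of any family containing $X$ is \'etale over the base at $[C]$. We get the following.

\begin{corollary}
In any irreducible projective family of Calabi--Yau threefolds, there are infinitely many $g$ such that the general member contains an isolated curve of genus $g$. In particular, this holds for the complete intersections of type $(5)$, $(2,4)$, $(3,3)$, $(2,2,3)$ and $(2,2,2,2)$.
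\end{corollary}

\begin{remark}
The assumption $H^1(\OO_X)=0$ is necessary. If $K_X$ is trivial and $H^1(\OO_X)\neq0$, then $X$ carries a nowhere vanishing vector field. This field cannot be everywhere tangent to a curve of genus at least $2$, so no such curve is isolated.

Note also that Theorem \ref{thm: main} does not prescribe the degree or the genus. In particular, it says nothing about rational curves.
\end{remark}

We outline the proof. Consider a union of complete intersection curves on which we impose more incidences than there are parameters. If the incidences hold up to a small nonzero error, one can hope to absorb the error by smoothing the nodes. Usually the small error comes from a deformation of $X$. Since $X$ is fixed, we need another source.

We fix finitely many curves, the \emph{guides}, and form chains of curves which slide along them. Passing from one curve of a chain to the next gives a system of contractions of a disc, and the images of these contractions cover the disc. Hence a chain of length $L$ can reach any position up to an error exponentially small in $L$ (Section \ref{section: guides}). Incidences between curves held by such chains fix the guides, because $X$ has no vector fields (Section \ref{section: tests}). Finally, the chains can be chosen so that their curves stay much further apart than the size of the error. A quantitative gluing result (Section \ref{section: smoothing}) then smooths all nodes (Section \ref{section: proof}).

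Several ingredients have their origin elsewhere. The description of the normal bundle of a nodal union by sections with poles is used in \cite{HH} and \cite{GHS}. We glue maps along circles using the Hardy decomposition, following Robbin, Ruan and Salamon \cite{RRS}. Balanced smoothing parameters are analogous to self-stresses of bar frameworks \cite{Co}. The covering property of overlapping contractions is the mechanism behind the blenders of Bonatti and D\'iaz \cite{BD}.

\section{Smoothing a configuration of curves}\label{section: smoothing}
We fix a nonzero holomorphic $3$-form $\Omega$ and a Hermitian metric on $X$.

\subsection{Complete intersection curves}
Let $H$ be at least the sixth power of a very ample line bundle and let $V=H^0(X,H)$. Let $M\subset\operatorname{Gr}(2,V)$ be the open set of those $W$ whose zero scheme $T$ is a smooth curve, and put $k=\dim M$. We write $T\in M$. These curves are connected of genus at least $2$.

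The Koszul complex and $H^1(\OO_X)=H^2(H^{-1})=0$ show that $H^0(H|_T)=V/W$. So the tangent space of $M$ at $T$ is $H^0(N_T)$. We use two consequences of the choice of $H$.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $H^0(N_T)\to N_T|_Z$ is surjective for every subscheme $Z\subset T$ of length at most $4$.
\item\label{M2} Given at most two points of $X$ with tangent directions, and finitely many curves, there is a $T\in M$ through these points, with these tangent directions, which meets the given curves nowhere else.
\end{enumerate}
The second follows from Bertini's theorem, since $I_Z\otimes H$ is globally generated when $Z$ has length at most $4$.

\subsection{The linearized problem}
\begin{definition}
A \emph{configuration} is a finite set of curves in $M$, its \emph{components}, together with a finite set of joints. A \emph{joint} $e$ consists of points $y\in T$ and $\tilde y\in\tT$ on two different components, local coordinates $\xi$ on $T$ and $\zeta$ on $\tT$ centered at them, and a chart of $X$ containing both points in which $\Omega$ is the standard form. We require $t=\partial/\partial\xi$ and $\tilde t=\partial/\partial\zeta$ to be independent vectors of $\C^3$. If $y=\tilde y$, the joint is a \emph{node}.
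\end{definition}

Put $\nu_e=\Omega(t,\tilde t,\cdot)$ and call $g_e=\nu_e(\tilde y-y)$ the \emph{gap} of $e$. The joint defines linear forms
\[\ell_{e,T}(u)=\nu_e(u(y)),\qquad \ell_{e,\tT}(u)=-\nu_e(u(\tilde y))\]
on $H^0(N_T)$ and $H^0(N_{\tT})$. For $u=(u_T)\in\bigoplus_TH^0(N_T)$ let
\[(Bu)_e=\ell_{e,T}(u_T)+\ell_{e,\tT}(u_{\tT}).\]
A vector $\tau=(\tau_e)$ is \emph{balanced} on $T$ if $\sum_e\tau_e\ell_{e,T}=0$, where the sum runs over the joints on $T$. So $B^t\tau=0$ means that $\tau$ is balanced on every component.

We will replace the joint $e$ by a neck $\xi\zeta=\tau_e$. To first order, this displaces $T$ by a field with principal part $\tau_e\tilde t/\xi$. Let $S_e$ be the section of $N_T$ which is smooth except for the principal part $\tilde t/\xi$ at $y$, whose $\dbar$ away from $y$ is a harmonic form, and which is orthogonal to $H^0(N_T)$. Define $S_e$ on $\tT$ in the same way using $t/\zeta$, and let it be zero on the other components. The form $\Omega$ identifies $N_T^*\otimes K_T$ with $N_T$. By Serre duality, $\sum\tau_eS_e$ is meromorphic on $T$ if and only if $\tau$ is balanced on $T$.

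Near $y$ and $\tilde y$, lift $\sum_{e'}\tau_{e'}S_{e'}$ to vector fields $\tau_e\tilde t/\xi+v$ and $\tau_et/\zeta+\tilde v$ with $v$ and $\tilde v$ smooth. Then
\[(G\tau)_e=\nu_e\bigl(v(y)-\tilde v(\tilde y)\bigr)\]
does not depend on the lifts. The \emph{linear system} of the configuration is
\begin{equation}\label{eq: linear system}
B^t\tau=0,\qquad Bu+G\tau=g.
\end{equation}
At a node, a different choice of chart and coordinates only multiplies the corresponding row and column by a nonzero constant.

\begin{lemma}\label{lemma: G}
\begin{enumerate}
\item Let $e(x)$ be nodes on a fixed curve $K$ which depend holomorphically on a parameter $x$, such that $x\mapsto y(x)\in K$ is an embedding. Then the contribution of $K$ to $G_{e(x),e(x')}$ extends continuously to $x=x'$.
\item Let two curves of $M$ be tangent at a point and have different $2$-jets there. Turn the tangent of one of them through a small angle $\theta$ in a general direction. At the resulting node $e$, both $\nu_e$ and $S_e$ are $O(\theta)$, while $|G_{ee}|/\theta^2\to\infty$ as $\theta\to0$.
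\end{enumerate}
\end{lemma}
\begin{proof}
In 1., up to a continuous term, the contribution is
\[\Omega\bigl(t(x),\tilde t(x),\tilde t(x')\bigr)\big/\bigl(y(x)-y(x')\bigr).\]
The numerator is holomorphic and vanishes on the diagonal.

For 2., choose the chart such that $T$ is the first axis and $\tT$ is
\[\gamma(\zeta)=\bigl(\zeta,\ \theta\zeta+O(\zeta^2),\ \kappa\zeta^2+O(\zeta^3)\bigr).\]
Since the direction is general, $\kappa$ has a nonzero limit. The form $\nu_e$ is $\theta$ times the third coordinate. Modulo the tangent directions the two principal parts are $(0,\theta,0)/\xi$ and $-(0,\theta,0)/\zeta$, so $S_e=O(\theta)$.

The lift on $T$ is $(1,0,0)/\xi$ plus a field of size $O(\theta)$. The lift on $\tT$ is $\gamma'(\zeta)/\zeta$ plus a field of size $O(\theta)$. The constant term of $\gamma'(\zeta)/\zeta$ has third coordinate $2\kappa$. Hence $G_{ee}=-2\kappa\theta+O(\theta^2)$.
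\end{proof}

\subsection{The nonlinear problem}
The number of components will tend to infinity and the joints will approach each other. So we need a gluing statement with polynomial losses. We consider a sequence of configurations whose components lie in a compact subset of $M$, whose charts and coordinates have uniform size and bounded distortion, and in which the angles between $t$ and $\tilde t$ are bounded below.

\begin{proposition}\label{prop: gluing}
There is an absolute constant $p$ with the following property. Assume that for positive numbers $\eta\to0$ and $\eps\le\eta^p$ the configurations satisfy:
\begin{enumerate}[label=(\alph*)]
\item There are at most $1/\eta$ components and joints, and the joints on each component are at least $\eta$ apart.
\item Two points on different components at distance less than $\eta^2$ lie within $\eta^{3/2}$ of a joint of these two components.
\item $|y-\tilde y|=O(\eps)$ at all joints.
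\item The matrix of \eqref{eq: linear system} has an inverse of norm at most $1/\eta$.
\end{enumerate}
Let $\tau^0$ be the $\tau$-part of the solution of \eqref{eq: linear system}. Then far enough in the sequence there is a $\tau$ with $|\tau_e-\tau^0_e|\le\eps^{3/2}$ for all $e$, such that for every component $T$
\begin{equation}\label{eq: almost balanced}
\Bigl|\sum_{e\text{ on }T}\tau_e\ell_{e,T}\Bigr|\le\eps^{1/2}\max_{e\text{ on }T}|\tau_e|.
\end{equation}
If all $\tau_e$ are nonzero, then there is a smooth curve $C\subset X$ with $H^0(N_C)=0$, within Hausdorff distance $\eta$ of the configuration, which is obtained topologically by replacing each joint by a neck.
\end{proposition}
\begin{proof}
We write $P$ for any quantity bounded by $\eta^{-a}$ with $a$ an absolute constant. Constants which depend on the sequence are at most $1/\eta$ eventually, so they do not affect $a$.

\emph{The equations.} Let $r$ be a fixed small multiple of $\eta$ such that the discs $|\xi|\le4r$ on each component are disjoint. Let $T^\circ$ be $T$ without the discs $|\xi|<r$. The unknowns are the $\tau_e$ and, for each $T$, a vector field $v$ along $T^\circ$ of class $C^{1,1/2}$ and a Beltrami differential $\mu$ of class $C^{1/2}$ which vanishes on the discs $|\xi|\le2r$. We use the maximum of all the norms.

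Put $f=\exp v$. In the chart of a joint, split the Fourier series of $f$ on $|\xi|=r$ into its negative, constant and positive parts, $f=f_-+f_0+f_+$. Do the same for the map $\tilde f$ on $|\zeta|=r$. The positive parts extend holomorphically to the discs. The equations are
\begin{equation}\label{eq: nonlinear}
\dbar_\mu f=0,\qquad f_-(\xi)=\tilde f_+(\tau_e/\xi),\qquad \tilde f_-(\zeta)=f_+(\tau_e/\zeta),\qquad f_0=\tilde f_0.
\end{equation}
Let $C_\tau$ be obtained by gluing the necks $\{\xi\zeta=\tau_e,\ |\xi|,|\zeta|\le r\}$ to the curves $(T^\circ,\mu)$. A solution of \eqref{eq: nonlinear} gives a holomorphic map $F:C_\tau\to X$, equal to $f_0+f_+(\xi)+\tilde f_+(\zeta)$ on a neck.

After parallel transport in the first equation, \eqref{eq: nonlinear} reads $\Psi=0$ for a map $\Psi$ of Banach spaces. The Fourier projections are bounded on H\"older spaces, and rescaling the circles costs a power of $r$. The function $\tilde f_+$ is only evaluated on $|\zeta|\le r/2$ if $|\tau_e|\le r^2/2$. Each equation involves at most two components. Hence $\Psi$ has second derivative at most $P$ on a ball of radius $1/P$, and $\|\Psi(0)\|\le P\eps$.

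\emph{The derivative.} Up to sign conventions for $\mu$, the derivative of $\Psi$ at $0$ is
\[(v,\mu,\tau)\mapsto\bigl(\dbar v-\mu,\ \ v_--\tau_e\tilde t/\xi,\ \ \tilde v_--\tau_et/\zeta,\ \ v_0-\tilde v_0\bigr),\]
where $\mu$ is viewed as a form with values in the tangent bundle of $T$. We construct a right inverse of norm at most $P$.

Use the Cauchy transform on the annuli $r\le|\xi|\le4r$, the holomorphic extension of negative Fourier series to $|\xi|\ge r$, and cutoff functions. This reduces us to data whose second and third entries vanish and whose first entry $a$ vanishes on $|\xi|\le3r$. Extend $a$ by zero to $T$.

We look for the normal part of $v$ in the form $w+u_T+\sum\tau_eS_e$, where $w$ is the Green's operator solution of $\dbar w=a$ in $N_T$ modulo harmonic forms. The harmonic parts have to match, and the last equation has to hold after applying $\nu_e$. This is the system \eqref{eq: linear system} with a right hand side bounded by $P$ times the data. We solve it by (d).

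Lift the normal part to a vector field which is meromorphic on $|\xi|\le2r$ with principal part $\tau_e\tilde t/\xi$. The remaining error in $v_0-\tilde v_0$ lies in the span of $t$ and $\tilde t$. We remove it by adding multiples of $\partial/\partial\xi$ and $\partial/\partial\zeta$, cut off outside these discs. The remaining error in the first equation is tangential and vanishes on the discs, so we can take it as $\mu$.

By the quantitative implicit function theorem, for $p$ large $\Psi$ has a zero of norm at most $P\eps$. It differs from the solution of the linearized equation by at most $P\eps^2$, and the derivative of $\Psi$ is surjective there. This gives the estimate for $\tau-\tau^0$.

\emph{Proof of \eqref{eq: almost balanced}.} Fix $T$ and let $h=\max_{e\text{ on }T}|\tau_e|$. By \eqref{eq: nonlinear},
\[f_-=\tau_e\tilde t/\xi+O(P\eps h).\]
On each disc $|\xi|\le2r$ replace $f$ by $f_0+f_++\chi f_-$, where $\chi$ is $0$ near $|\xi|\le r$ and $1$ near $|\xi|=2r$. We get a map of the closed surface $T$ which is $P\eps$-close to the inclusion. It is holomorphic up to the terms $\dbar\chi\cdot f_-$.

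Since the tangent space of $M$ is $H^0(N_T)$, there is a $T'\in M$ within $P\eps$ of $T$ such that the image of this map is the normal graph over $T'$ of a section $w$ orthogonal to $H^0(N_{T'})$. We have $\|w\|\le P\eps$ and
\[\dbar w=\sum_e\dbar\chi\cdot\tau_e\tilde t/\xi+O\bigl(P\eps h+P\eps\|w\|\bigr)\quad\text{in }N_{T'}.\]
The Schauder estimate gives $\|w\|\le Ph$. Now pair the equation with $H^0(N_{T'})$. The left side gives zero, and the sum gives a nonzero constant times $\sum\tau_e\ell_{e,T}$, up to $O(P\eps h)$. So $|\sum\tau_e\ell_{e,T}|\le P\eps h$, which implies \eqref{eq: almost balanced}.

\emph{The curve.} Assume that all $\tau_e\neq0$, so that $C_\tau$ is smooth. On a neck, enlarged to $|\xi|,|\zeta|\le3r/2$, the map $F$ is the restriction of a map of the bidisc which is $C^1$-close to $y+\xi t+\zeta\tilde t$. On $T^\circ$ it is $C^1$-close to the inclusion. So it is an embedding on each of these pieces. Every point is mapped within $P\eps^{1/2}$ of the corresponding point of the configuration, so (b) shows that $F$ is injective. Let $C$ be its image.

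The enlarged necks are Stein. So each class in $H^1(F^*T_X)$ has a Dolbeault representative supported in the interiors of the $T^\circ$. Apply the surjectivity of the derivative of $\Psi$ to this representative, with zero in the other entries. This shows that the class comes from a first order deformation of $C_\tau$. Thus $H^1(T_C)\to H^1(T_X|_C)$ is surjective and $H^1(N_C)=0$. Since $\chi(N_C)=0$, we get $H^0(N_C)=0$.
\end{proof}

We say that $k+1$ linear forms on $H^0(N_T)$ are a \emph{circuit} if any $k$ of them are independent. Suppose that the forms of the joints on $T$ are a circuit, varying in a compact set of circuits. Then for small $\eps$, \eqref{eq: almost balanced} shows that the $\tau_e$ on $T$ are either all zero or all nonzero, however small they are.

\section{Guides, tracks and probes}\label{section: guides}
From now on we fix $0<\lambda\le1/16$ with
\begin{equation}\label{eq: lambda}
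80\,\lambda^{1/(7p)}<1,
\end{equation}
where $p$ is the constant from Proposition \ref{prop: gluing}. Let $\Delta\subset\C$ be the open unit disc.

\subsection{Tracks}
Let $T\in M$ and let $u\in H^0(N_T)$ vanish nowhere. A \emph{guide} for $(T,u)$ is a curve $K\in M$ which meets $T$ in a single point $y$, with tangent direction $u(y)$ modulo the tangent $t$ of $T$. The form of this node is a multiple of $m_y(u')=\Omega(t,u(y),u'(y))$.

\begin{lemma}\label{lemma: guides}
Let $\ell_1,\dots,\ell_s$ be pairwise independent forms on $H^0(N_T)$ which do not vanish on $u$. For general $y_1,\dots,y_{k-1}\in T$, the $m_{y_j}$ are a basis of $u^\perp$. Together with any two of the $\ell_i$ they are a circuit.
\end{lemma}
\begin{proof}
If $m_y(u')=0$ for all $y$, then $u'$ is a holomorphic multiple of $u$, hence a constant one. So the $m_y$ span $u^\perp$. Since $T$ is irreducible, $k-1$ general ones are a basis, and so are $k-2$ general ones together with any given nonzero element of $u^\perp$. Thus all coordinates of $\ell_i(u)\ell_j-\ell_j(u)\ell_i$ in the first basis are nonzero. This means that the unique relation among the $k+1$ forms involves all of them.
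\end{proof}

Given guides at these $k-1$ points, the curves of $M$ near $T$ which meet all of them form a one-parameter family $T(x)$ with velocity $u$ at $T=T(0)$. We call it a \emph{track}.

\subsection{The transition maps}
Let $\mathcal A=\{b\in\frac\lambda2\Z[\sqrt{-1}]:|b|\le1+\lambda\}$. It has at most $20/\lambda^2$ elements. Consider the directed graph with two vertices $A$, $A'$ and the following edges, each labeled by an affine map.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
edge & $b\in\mathcal A$ & in & $\pm$ & out\\
\hline
source and target & $A\to A$ & $A\to A'$ & $A'\to A'$ & $A'\to A$\\
affine map & $\lambda x+b$ & $x/10$ & $x/10\pm1$ & $x/10$\\
\hline
\end{tabular}
\end{center}
We realize $k$ copies of this graph on $X$. The curves below are chosen one after the other using \ref{M2}, with no intersections other than the ones we name.
\begin{enumerate}
\item Take any $T_*\in M$. Choose $A_1,\dots,A_k\in M$, each meeting $T_*$ in one node, such that the $k$ forms on $H^0(N_{T_*})$ are a basis. Choose further curves $A_1',\dots,A_k'$. On each $A_i$ and $A_i'$ choose a general section $u$ of the normal bundle. It vanishes nowhere.
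\item For each $i$ and each edge, choose a curve $E$, a \emph{connector}, which meets the source curve and the target curve in one general node each, with general tangent directions. (For an edge from $A$ to $A$ these are two points of $A_i$.) By \ref{M1} there is a nowhere vanishing $u_E\in H^0(N_E)$ with $\nu(u_E)=\nu(u)$ at the first node and $\nu(u_E)=\lambda'\nu(u)$ at the second. Here $\lambda'$ is the slope of the affine map.
\item Choose $k-1$ guides for each $A_i$, $A_i'$ and $E$ as in Lemma \ref{lemma: guides}, taking for the $\ell_j$ the forms of the nodes already on that curve. We also require each guide to be tangent to $T_*$ at a general point of $T_*$.
\end{enumerate}
So each of the curves $A_i$, $A_i'$, $E$ lies on a track. For a given edge, the source curve with parameter $x$ meets a unique nearby connector $E(x)$ near the first node. This connector meets a unique target curve near the second node, with parameter $F(x)$. We call $F$ the \emph{transition map} of the edge. By construction, $F(0)=0$ and $F'(0)=\lambda'$.

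The $k+1$ forms on $E$ are a circuit. So moving one guide of $E$ transversally to its node changes $F(0)$ to first order. By \ref{M1} we can do this while keeping the guide tangent to $T_*$. For small $\delta>0$, move these guides by $O(\delta)$ such that $F(0)$ is $\delta$ times the constant term of the affine map. Then divide the parameters on all tracks by $\delta$. As $\delta\to0$, the transition maps converge to the affine maps of the table, uniformly on $|x|\le3$.

We fix a small $\delta$, and with it the guides. We write $F_b$, $F_{\rm in}$, $F_\pm$, $F_{\rm out}$ for the transition maps, dropping the index $i$, and only use parameters $|x|\le2$. The following properties hold.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} All transition maps send the disc $|x|\le2$ into itself. The $F_b$ change distances by a factor between $\lambda/2$ and $2\lambda$, and the other maps by a factor between $1/20$ and $1/5$. The images of $F_{\rm in}$, $F_+$ and $F_-$ are at least $1/2$ apart.
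\item\label{T2} Each $z\in\Delta$ equals $F_b(x)$ for some $b\in\mathcal A$ and $|x|\le1/2$.
\item\label{T3} A curve $T\in M$ near $T_*$ meets $A_i(z_i)$ for a unique $z_i=z_i(T)$. The map $(z_1,\dots,z_k)$ identifies a neighborhood $O$ of $T_*$ with $\Delta^k$. We call the curves in $O$ \emph{probes}. None of the sections $\partial/\partial z_i$ of $N_{T_*}$ vanishes at a point where a guide is tangent to $T_*$.
\item\label{T4} On a curve of a track, the forms of the $k-1$ nodes with its guides and of any two further nodes, at different ones of the places chosen in 1.\ and 2., are a circuit.
\item\label{T5} There is a $c>0$ such that the curves of a track with parameters $x,x'$ are at distance at least $c|x-x'|$. Near its first node, $E(x)$ is at distance at least $c|x-x'|$ from the source curve with parameter $x'$. Near its second node, it is at distance at least $c|F(x)-x'|$ from the target curve with parameter $x'$. A probe $T$ is at distance at least $c|z_i(T)-x|$ from $A_i(x)$.
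\end{enumerate}
Two of our curves can come close to each other only in the situations in \ref{T5}, at the node of a curve of a track with one of its guides, or if one is a probe and the other a probe or a guide.

\subsection{Addresses}
\begin{definition}
An \emph{address} of $z\in\Delta$ is a sequence $b_1,b_2,\ldots\in\mathcal A$ for which there are points $z^{(0)}=z,z^{(1)},z^{(2)},\dots$ with
\[z^{(j-1)}=F_{b_j}(z^{(j)}),\qquad |z^{(j)}|\le1/2\qquad(j\ge1).\]
An address of a probe $T$ consists of an address of each $z_i(T)$.
\end{definition}

Addresses exist by \ref{T2}, and $z=\lim_n F_{b_1}\circ\dots\circ F_{b_n}(0)$. If we keep the sequence $(b_j)$ and move the guides, this limit varies holomorphically. So a probe with an address $w$ follows the guides. Let
\[\U=\bigoplus_{K\text{ a guide}}H^0(N_K).\]
For $u\in\U$ we denote the resulting first order motion of the probe by $u_{T,w}\in H^0(N_T)$. The limit is uniform, so $u_{T,w}$ is continuous in $w$ for the product topology.

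\section{Incidences between probes determine the guides}\label{section: tests}
\begin{definition}
A \emph{test} is a node $(T,\tT,y)$ of a probe $T$ with a curve $\tT$ which is another probe or a guide. On each probe involved, we require that $y$ is not one of the $k$ points in \ref{T3}, and that the form of the node is nonzero on every $\partial/\partial z_i$. The test is \emph{addressed} if its probes are given addresses.
\end{definition}

The tests form a complex manifold. An addressed test $\alpha$ defines a linear form on $\U$,
\[R_\alpha(u)=\nu\bigl(u_{T,w}(y)-u_{\tT,\tilde w}(y)\bigr),\]
where for a guide $\tT$ the second term is the component $u_{\tT}$ of $u$.

\subsection{The forms $R_\alpha$ span}
\begin{proposition}\label{prop: span}
Let $\mathcal T$ be an open set of tests. Assume that every probe occurs in $\mathcal T$ together with another probe, and that every guide occurs in $\mathcal T$. Then the $R_\alpha$, for all tests in $\mathcal T$ and all their addresses, span $\U^*$.
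\end{proposition}
\begin{proof}
Assume that all these forms vanish on $u\in\U$. Let $T_1$ be a probe, and let $(T_1,T_2,y_0)\in\mathcal T$ with $T_2$ a probe. Choose small neighborhoods $O_1$, $O_2$, $U$ of $T_1$, $T_2$, $y_0$ such that all nodes $(T,\tT,y)\in O_1\times O_2\times U$ are in $\mathcal T$. By \ref{M1} we can assume that for each $y\in U$ the tangent directions of the curves of $O_j$ through $y$ form a nonempty open set.

\begin{claim}
There is a holomorphic vector field $Y$ on $U$ whose normal component along each $T\in O_1$ is $u_{T,w}$, for every address $w$.
\end{claim}

Fix $y\in U$ and three addressed curves $\tT_j\in O_2$ through $y$ with independent tangent vectors $\tilde t_j$. For $T\in O_1$ through $y$ with tangent vector $t$ we have
\[\Omega\bigl(t,\tilde t_j,u_{T,w}(y)\bigr)=\Omega\bigl(t,\tilde t_j,u_{\tT_j,\tilde w_j}(y)\bigr).\]
The right side is linear in $t$ and does not depend otherwise on $T$ or $w$. So $\Omega(t,\cdot,u_{T,w}(y))=\beta(t,\cdot)$ for a single bilinear form $\beta$. Since $\beta(t,t)=0$ on an open set, $\beta$ is skew. Hence $\beta=\Omega(\cdot,\cdot,Y(y))$ for a unique vector $Y(y)$, and $u_{T,w}(y)\equiv Y(y)$ modulo $t$.

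In particular, $u_T=u_{T,w}$ does not depend on $w$ when $T$ meets $U$. If $T_n\to T$, a subsequence of any addresses of the $T_n$ converges to an address of $T$. So $u_T$ is continuous in $T$, and $Y$ is continuous.

A general two-parameter subfamily of $O_1$ foliates a neighborhood of a given point. Let $Z$ be a holomorphic vector field generating this foliation. Then $Y\wedge Z$ is holomorphic along the leaves. So in local coordinates the matrix of distributions $D=(\partial Y_i/\partial\bar y_j)$ satisfies $(D\bar Z)\wedge Z=0$. For a constant matrix $D$, the conditions $(D\bar t)\wedge t=0$ for all $t$ in an open set force $D=0$, and finitely many $t$ suffice. Taking finitely many foliations with these directions at the given point, we get $D=0$ near it. This proves the claim.

It follows that $u_T$ is holomorphic in $T$ near $T_1$, as it is determined by its values on $T\cap U$. Consider the manifold of triples $(T,\tT,y)$ with $T$ and $\tT$ both near $T_1$ and $y\in T\cap\tT$. On it the holomorphic identity
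\[\Omega\bigl(t,\tilde t,u_T(y)-u_{\tT}(y)\bigr)=0\]
holds for $y\in U$. Hence it holds in a neighborhood of the connected set $\{(T_1,T_1,y):y\in T_1\}$. The linear algebra above now extends $Y$ to a holomorphic vector field on a neighborhood of the whole curve $T_1$.

Let $h_1,h_2$ be the equations of $T_1$, and let $T^{(n)}$ be defined by $h_1^n,h_2^n$. For large $n$, Serre duality and Serre vanishing give
\[H^1(T_X\otimes H^{-n})=H^2(T_X\otimes H^{-2n})=0.\]
By the Koszul complex, $H^0(X,T_X)\to H^0(T_X|_{T^{(n)}})$ is surjective. But $h^0(T_X)=h^0(\Omega_X^2)=h^2(\OO_X)=h^1(\OO_X)=0$. So $Y$ vanishes to infinite order along $T_1$, and $u_{T_1}=0$.

Thus $u_{T,w}=0$ for all addressed probes. For a guide $K$, the tests in $\mathcal T$ now say that $u_K(y)$ is proportional to $t$ in $N_K$, for an open set of points $y\in K$ and directions $t$. So $u_K=0$.
\end{proof}

\subsection{The choice of the tests}
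An address of $z_i(T)$ describes an infinite chain of curves attached to the probe $T$. The chain consists of $A_i(z^{(0)})$, the connector of the edge $b_1$, then $A_i(z^{(1)})$, and so on. Each of its curves is joined to its guides. We treat curves at different places in these chains as different components, even if they coincide in $X$.

Let $\alpha$ be an addressed test. By \ref{T3} and \ref{T4} there is a unique vector $\sigma_\alpha$, indexed by the test node and the nodes of its chains, which is $1$ at the test node and is balanced on the probes and on all curves of the chains. Evaluate the balancing conditions on the velocities of the tracks. This shows that, in passing a connector, the entries are multiplied by the derivative of the transition map, up to a bounded normalization. So they decay geometrically along the chains.

Extend $u\in\U$ to the chains and probes by the motion which preserves all nodes other than the test. Then $\sigma_\alpha^tBu=R_\alpha(u)$. So $R_\alpha$ is the part of $B^t\sigma_\alpha$ belonging to the guides.

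Consider finitely many addressed tests, such that tests on the same guide are at different points. By Lemma \ref{lemma: G}.1 the entries of $G$ are defined and bounded, even if nodes of the chains coincide on a guide. So the sums
\[Q_{\alpha\beta}=\sigma_\alpha^tG\sigma_\beta\]
converge absolutely. Let $R$ be the matrix with rows $R_\alpha$.

\begin{proposition}\label{prop: tests}
There are finitely many addressed tests such that
\begin{equation}\label{eq: reduced}
\begin{pmatrix}0&R^t\\R&Q\end{pmatrix}
\end{equation}
is invertible, and such that $R^ts=0$ has a solution $s$ with no zero entry.
\end{proposition}
\begin{proof}
We use nearly tangent tests. Given a probe $T$, take a general $y\in T$ and a nearby probe $\tT$ which is tangent to $T$ at $y$ with a different $2$-jet. Then turn the tangent of $\tT$ through a small angle $\theta$ in a general direction. Given a guide $K$, take a general $y\in K$ near its point of tangency with $T_*$, and a probe near $T_*$ which is tangent to $K$ at $y$ with a different $2$-jet. Then turn the probe in the same way.

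This is possible by \ref{M1}. The sections $\partial/\partial z_i$ do not vanish at $y$, so we obtain tests. However small we require $\theta$ to be in each case, neighborhoods of these tests form a set $\mathcal T$ as in Proposition \ref{prop: span}. We can also avoid finitely many given points on the guides.

Let $d=\dim\U$. First choose tests $\alpha_1,\dots,\alpha_d$, one at a time, such that the $R_{\alpha_j}$ are a basis of $\U^*$. For these tests, \eqref{eq: reduced} is invertible.

Next we add tests $\beta_1,\dots,\beta_d$, one at a time. For a nearly tangent test $\beta$ with node $e$, Lemma \ref{lemma: G}.2 shows that the new off-diagonal entries of \eqref{eq: reduced} are $O(\theta)$ and that $Q_{\beta\beta}=G_{ee}+O(\theta^2)$, uniformly in the addresses. So the Schur complement of the previous matrix is $G_{ee}+O(\theta^2)$, which is nonzero for small $\theta$. Hence all tests in a suitable $\mathcal T$ preserve invertibility. By Proposition \ref{prop: span} we can choose $\beta_j$ among them such that the coefficient of $R_{\alpha_j}$ in $R_{\beta_j}$ is nonzero.

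On the kernel of $R^t$, the coordinates $s_{\beta_j}$ are free, and $s_{\alpha_j}$ depends nontrivially on $s_{\beta_j}$. So a general element of the kernel has no zero entry.
\end{proof}

We fix these tests and the vector $s$, and put $q=Qs$. Then \eqref{eq: reduced} maps $(0,s)$ to $(0,q)$.

\section{Proof of Theorem \ref{thm: main}}\label{section: proof}
We now replace the infinite chains by finite ones and open the tests slightly.

\subsection{Closed chains}
Let $b_1,\dots,b_L\in\mathcal A$ and $\omega=(\omega_1,\dots,\omega_n)\in\{+,-\}^n$. By \ref{T1} and the contraction principle, the equations
\begin{equation}\label{eq: closed chain}
x_{j-1}=F_{b_j}(x_j),\qquad x'_0=F_{\rm in}(x_0),\qquad x'_l=F_{\omega_l}(x'_{l-1}),\qquad x_L=F_{\rm out}(x'_n),
\end{equation}
for $1\le j\le L$ and $1\le l\le n$, have a unique solution. The curves $A_i(x_j)$ and $A_i'(x_l')$, together with the connectors between them, form a cycle of nodes. We call it a \emph{closed chain} with \emph{first curve} $A_i(x_0)$.

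We consider configurations of the following kind. The components are the guides, one or two probes for each test, and $k$ closed chains for each probe, one for each $i$. Every curve of a chain is joined by nodes to its guides and to its two neighbors. Each probe is joined by nodes to the first curves of its $k$ chains, and this determines the probe. Finally, there is a joint for each test, possibly with nonzero gap. We require the first $n_0$ letters $b_j$ of each chain to be those of the corresponding address.

\begin{lemma}\label{lemma: linear system}
If $n_0$ is large enough, then for all these configurations the matrix of \eqref{eq: linear system} is invertible, and the norm of its inverse is bounded by a polynomial in the number of components.

Assume that the gaps of the tests are $\eps(q+o(1))$. Then $|\tau^0_e|/\eps$ is bounded below by a positive constant for all joints $e$ on the probes and on the first curves, with the possible exception of the nodes with the connectors of the edge \emph{in}.
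\end{lemma}
\begin{proof}
Let $B_0$ be the block of $B$ formed by the components other than guides and the joints other than tests. It is square, since there are $k$ such joints for each such component.

We solve $B_0u=h$. The rows of the nodes with guides determine $u$ on each curve of a chain up to a multiple of the velocity of its track. The remaining rows of a chain are a cyclic recurrence for these multiples. Its factors are the derivatives of the transition maps, which have absolute value at most $1/5$. The motion of the probes is then determined by \ref{T3}. So $B_0^{-1}$ is uniformly bounded in the maximum norm.

Hence for each test $\alpha$ there is a unique vector $\sigma'_\alpha$ which is $1$ at $\alpha$, is $0$ at the other tests, and is balanced on all components other than guides. Use $B_0$ and $B_0^t$ to eliminate the corresponding unknowns from \eqref{eq: linear system}. What remains is the matrix \eqref{eq: reduced} formed with the $\sigma_\alpha'$ in place of the $\sigma_\alpha$.

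The entries of $\sigma'_\alpha$ decay geometrically as we follow a closed chain from its first curve through $x_1,\dots,x_L,x_n',\dots,x_0'$, and the entries of $G$ are uniformly bounded by Lemma \ref{lemma: G}.1. Also, for $j\le n_0$ the point $x_j$ is within $3(2\lambda)^{n_0-j}$ of the point $z^{(j)}$ of the address. So the remaining matrix converges to that of Proposition \ref{prop: tests} as $n_0\to\infty$, uniformly in all other choices. This proves the first assertion.

For the second, we have $\tau^0=\eps\sum s'_\alpha\sigma'_\alpha$ with $s'$ close to $s$. At the joints in question, $\sigma'_\alpha$ is close to $\sigma_\alpha$. The entries of $\sigma_\alpha$ on a probe are nonzero by the definition of a test. Those on a first curve are then nonzero by \ref{T4}.
\end{proof}

\subsection{Separating the curves}
We fix $n_0$ as in Lemma \ref{lemma: linear system}. For large $L$ put
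\[m=\lceil L/(7p)\rceil,\qquad n=\lceil3\log_2L\rceil,\qquad \eps=\lambda^{L/2}.\]

\begin{lemma}\label{lemma: separation}
For all large $L$ there is a configuration as above with the following properties.
\begin{enumerate}
\item The gaps of the tests are $\eps q+O((2\lambda)^L)$.
\item The parameters of any two components on the same track $A_i$ or $A_i'$ differ by at least $\lambda^{2m}$.
\item Outside fixed small neighborhoods of the joints of the tests, the distances of the probes from each other and from the guides are bounded below independently of $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The probes.} Move the probes slightly, preserving the test nodes. By \ref{M1}, after a general such move they meet each other and the guides only at these nodes. We work in a fixed small neighborhood of this position, where 3.\ holds. For each coordinate $z=z_i(T)$ of each probe, the first $n_0$ letters of its address still define points $z^{(1)},\dots,z^{(n_0)}\in\Delta$. Continue by a fixed measurable choice in \ref{T2} to get letters $b_1,\dots,b_L$ and points $z^{(j)}\in\Delta$.

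We choose the probes at random on the submanifold where the gaps of the tests equal $\eps q$. By the definition of a test, all partial derivatives of a gap with respect to the coordinates of its probes are nonzero. So each $z_i(T)$, and each pair $(z_i(T),z_i(\tT))$ for two different probes, has a density which is bounded independently of $L$.

Let $\rho=\lambda^{m/2}$. We claim that with probability tending to $1$, any two of the points $z^{(j)}$ belonging to the same track are at least $\rho$ apart. Fix a word $b_1,\dots,b_j$. If $l<j$ and $|z^{(l)}-z^{(j)}|<\rho$, then $z^{(j)}$ is within $2\rho$ of the fixed point of $F_{b_{l+1}}\circ\dots\circ F_{b_j}$. If $z^{(j)}$ is within $\rho$ of a given point belonging to another probe, it also lies in a given disc of radius $2\rho$. In both cases $z$ lies in a set of area at most $4\pi\rho^2(2\lambda)^{2j}$. There are at most $(20/\lambda^2)^j$ words. So the probability of failure is
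\[O\bigl(L^2\,80^L\lambda^m\bigr),\]
which tends to zero by \eqref{eq: lambda}. Fix a successful choice, and with it the letters of all chains.

For any choice of the signs $\omega$, the solution of \eqref{eq: closed chain} satisfies
\[|x_j-z^{(j)}|\le3(2\lambda)^{L-j}.\]
Taking $j=0$, we see that the probes determined by the closed chains are within $O((2\lambda)^L)$ of the chosen ones. This gives 1.\ and 3. Since $2\lambda\le\lambda^{1/2}/2$, we also see that the $x_j$ with $j\le L-m$ on a given track are at least $\rho/2$ apart.

\emph{The tracks $A_i'$.} Write two different parameters $x'_l$ as compositions of the maps $F_\pm$ and $F_{\rm in}$ applied to points $x_0$, and cancel their common outer maps. We reach either two different outer maps, or $F_{\rm in}$ applied to the points $x_0$ of two different chains. By \ref{T1}, the two parameters differ by at least $20^{-n-1}\rho/2$. For large $L$ this exceeds $\lambda^{2m}$.

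\emph{The signs.} It remains to treat the pairs on $A_i$ in which one parameter $x_j$ has $j>L-m$. Choose the sign sequences of all chains independently and uniformly at random. By the same cancellation argument, different sequences $\omega$ for a chain give values of $x_L$ which are at least $20^{-n-1}$ apart.

Condition on the signs of all chains except the one containing $x_j$. If the other parameter belongs to another chain, it is now fixed. If it belongs to the same chain, we can assume that it is $x_l$ with $l<j$, and it is then a function of $x_j$ with Lipschitz constant at most $1/2$. In either case, changing $\omega$ changes the difference of the two parameters by at least
\[\tfrac12(\lambda/2)^m\,20^{-n-1}>2\lambda^{2m}.\]
So at most one of the $2^n$ sequences makes this difference smaller than $\lambda^{2m}$. There are $O(L^2)$ pairs and $2^n\ge L^3$. Hence some choice of signs satisfies 2.
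\end{proof}

\subsection{Smoothing all nodes}
We apply Proposition \ref{prop: gluing} to the configurations of Lemma \ref{lemma: separation}, with $\eta=\lambda^{3m}$. For large $L$ we have $3mp\le L/2$, so $\eps\le\eta^p$. There are $O(L)$ components and joints.

The parameter of a connector is that of its source curve. So Lemma \ref{lemma: separation} also separates the connectors on a common track. Together with \ref{T5} and the uniform transversality at the joints, it gives (a) and (b). Condition (c) holds because $(2\lambda)^L=o(\eps)$, and (d) follows from Lemma \ref{lemma: linear system}. Let $\tau$ be the vector provided by Proposition \ref{prop: gluing}.

\begin{claim}
All $\tau_e$ are nonzero.
\end{claim}
\begin{proof}
For the joints named in Lemma \ref{lemma: linear system}, this follows from $|\tau_e-\tau_e^0|\le\eps^{3/2}$. They include the node between the first curve of a chain and the connector of $b_1$.

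Every curve of the chain other than the first has exactly $k+1$ nodes, whose forms are a circuit by \ref{T4}. By \eqref{eq: almost balanced}, if one $\tau_e$ on such a curve is nonzero, then all of them are. We follow the chain from the connector of $b_1$ to the connector of the edge \emph{in}. This covers all remaining nodes, including the one which closes the chain.
\end{proof}

We obtain a smooth curve $C\subset X$ with $H^0(N_C)=0$. The configuration is connected: all chains on $A_i$ meet the guides of $A_i$, each probe meets a chain for every $i$, and every guide carries a joint because the matrix of \eqref{eq: linear system} is invertible. So $C$ is connected. Its genus is at least the sum of the genera of the components, which exceeds $L$.

Finally, let finitely many nonempty open subsets of $X$ be given. Take $H$ so positive that some $T_*\in M$ meets all of them. For small $\delta$ every probe meets all of them, and for large $L$ so does $C$. This proves Theorem \ref{thm: main}.\qed

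\end{document}
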